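\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Div}{div}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\Lt}{\widetilde{L}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Nt}{\widetilde{N}}
\newcommand{\Pt}{\widetilde{P}}
\newcommand{\Qt}{\widetilde{Q}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Ob}{\Omega_{\mathrm{b}}}

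\begin{document}

\title[A uniform answer to Levin's question]{A uniform answer to Levin's question for abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a curve generating an abelian variety $A$ of dimension $g\geq 3$, and let $X$ be either a subvariety of codimension at least $3$ or a translate of $C$. We prove that, unless $[n]X$ contains $C$, it meets $C$ in a number of points that is bounded in terms of $g$ and the degrees of $C$ and $X$. The bound depends neither on $n$ nor on $A$. The main tool is a Vojta inequality that needs no large height hypothesis and is uniform in $A$. Granting Vojta's conjecture for points of bounded degree, a proof of which has recently been claimed, we also bound the intersection of $C$ with all these multiples together, uniformly over number fields of bounded degree.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
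\tableofcontents

\section{Introduction}

The conjectures of Zilber \cite{Zil} and Pink \cite{Pink} predict that a subvariety of a semiabelian variety rarely meets algebraic subgroups of large codimension. One of the simplest cases beyond curves goes back to Levin \cite[Notes to Chapter 1]{Zan}, who asked which points of one curve have a multiple on a second curve. Bays and Habegger \cite{BH} and Boxall \cite{Box} obtained partial answers for tori, and Smith \cite{Smi} for powers of simple abelian varieties. Barroero, Dill, and K\"uhne \cite{BDK} settled the question for abelian varieties of dimension at least $3$. A preprint of OpenAI \cite{OAI} claims the full Zilber--Pink conjecture for abelian varieties over $\Qbar$.

These are finiteness theorems for one abelian variety at a time. For the Mordell--Lang problem one now knows bounds that do not depend on the abelian variety, by work of Dimitrov, Gao, and Habegger \cite{DGH}, K\"uhne \cite{Kue21}, and Gao, Ge, and K\"uhne \cite{GGK}. They do not apply to Levin's question: the degree of $[n]X$ grows with $n$, and the points in question do not lie in a group of bounded rank. In this article we prove uniform bounds for it, and we allow one of the two curves to be replaced by a variety of higher dimension.

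A subvariety \emph{generates} $A$ if it lies in no translate of a proper abelian subvariety. We consider the following data.
\begin{itemize}
\item[(H)] $A$ is an abelian variety of dimension $g\geq3$ with an ample line bundle $L$. Further, $C\subseteq A$ is an irreducible curve generating $A$, and $X\subseteq A$ is an irreducible subvariety, both of $L$-degree at most $d$. Either $\dim X\leq g-3$ or $X$ is a translate of $C$.
\end{itemize}

\begin{theorem}\label{thm:one}
There is a constant $c=c(g,d)$ with the following property. For all data as in \textup{(H)} over an algebraically closed field of characteristic $0$, and every $n\in\IZ$ with $C\not\subseteq[n]X$,
\[ \#(C\cap[n]X)\leq c. \]
\end{theorem}

In particular, all these points have degree at most $c$ over any field of definition of $A$, $C$, and $X$. This brings the problem within the range of Vojta's conjecture \cite[Conjecture 2.3]{Voj98}. For a number field $E$, put $d(E)=\log|\mathrm{Disc}\,E|/[E:\IQ]$. We need the case of an empty boundary divisor.
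\begin{itemize}
\item[(V)] Let $Y$ be a smooth, projective, geometrically integral variety over a number field $K$, let $H$ be ample on $Y$, and let $D\geq1$ and $\varepsilon>0$. Then
\[ h_{K_Y}(p)\leq d(K(p))+\varepsilon h_H(p)+O(1) \]
for all $p\in Y(\Qbar)$ with $[K(p):K]\leq D$ outside a proper closed subset of $Y$.
\end{itemize}
OpenAI has recently claimed a proof of (V); see \cite[Theorem $\mathrm V_0$]{ZZ}, from which we take the formulation. We have not checked that proof, so we keep (V) as an explicit hypothesis. It is used only in Section \ref{sec:total}.

\begin{theorem}\label{thm:all}
Assume \textup{(V)}. There is a constant $c=c(g,d,D)$ such that, for all data as in \textup{(H)} defined over a number field of degree at most $D$,
\[ \#\bigcup_{n\in\IZ,\ C\not\subseteq[n]X}(C\cap[n]X)(\Qbar)\leq c. \]
\end{theorem}

The points counted here have arbitrary degree and height, and the bound involves neither the height of $A$ nor a Mordell--Weil rank. For Jacobians we obtain a uniform abelian counterpart of the theorem of Bays and Habegger.

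\begin{corollary}\label{cor:jac}
Assume \textup{(V)}. Let $C$ be a smooth projective curve of genus $g\geq3$, embedded in its Jacobian over a number field of degree at most $D$. Then at most $c(g,D)$ points $x\in C(\Qbar)$ satisfy $nx\in C$ for some integer $n$ with $|n|\geq2$.
\end{corollary}

Both theorems rest on the following unconditional inequality. We write $\hh$ for the N\'eron--Tate height of $L\otimes[-1]^*L$, and $h^+(A)=\max\{1,h_{\mathrm{Fal}}(A)\}$ with $h_{\mathrm{Fal}}$ the stable Faltings height.

\begin{theorem}\label{thm:ineq}
There is a constant $c=c(g,d)$ with the following property. Consider data as in \textup{(H)} over $\Qbar$, and suppose that $X$ generates $A$ and has finite stabilizer. For every integer $n$ with $|n|\geq c$ there are a point $u\in A(\Qbar)$, a closed subset $Z\subsetneq X$ of degree at most $c$, and a set $\Sigma\subseteq C(\Qbar)$ of at most $c$ points such that
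\[ \hh(nx-y)\geq c^{-1}\bigl(n^2\hh(x+u)+\hh(y+nu)+n^2h^+(A)\bigr) \]
for all $x\in (X\setminus Z)(\Qbar)$ and $y\in C(\Qbar)\setminus\Sigma$.
\end{theorem}

The inequalities of Vojta \cite{Voj91} and R\'emond \cite{Rem} concern points whose height is large compared with that of $A$. This restriction was removed in \cite{BDK} for two fixed curves, with constants depending on the curves. Theorem \ref{thm:ineq} is a uniform version of that result.

Our results fall short of what one expects in two respects. First, (H) should only require $\dim X\leq g-2$; as it stands, two unrelated curves in an abelian threefold are not covered. The extra codimension is needed in the first step of the proof of Proposition \ref{prop:lower} and nowhere else. Second, the dependence on $D$ in Theorem \ref{thm:all} should be unnecessary. Removing it is a problem on Pink's conjecture for abelian schemes, outside the non-degenerate case treated in \cite{BCGT}.

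We now sketch the proofs. As in \cite{BDK}, which builds on \cite{Voj91,Fal91}, we prove Theorem \ref{thm:ineq} by constructing a small section on $X\times C$ and studying its index. The section comes from a lower bound for the height of the variety $[n]X-C$. In \cite{BDK} and \cite{OAI}, such bounds are obtained by equidistribution at one archimedean place. We need a bound that grows linearly with $h^+(A)$, and we argue differently. The height of $[a]X+[b]C$ is a quadratic form in $(a,b)$. We compute its first coefficient by a Deligne pairing along $C$ and find that it dominates the height of $X$ (Lemma \ref{lem:leading}). The form could still nearly vanish at $(n,-1)$ if $C$ has much larger height than $X$. In that case, a second copy of $C$ shows that $X+C-C$ has small height, and a descent argument (Proposition \ref{prop:descent}) shows the same for a translate of $C$. In place of the product theorem we use multiplier ideals (Proposition \ref{prop:zero}), which bound all exceptional points at once.

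For Theorem \ref{thm:all}, suppose that there are many solutions $y_j=n_jx_j$. The discriminant of the field of $y_j$ is controlled by the height of $x_j$, which is much smaller than that of $y_j$. Then (V) forces the $y_j$ to be nearly equal in the N\'eron--Tate norm. The differences of the $x_j$ are therefore nearly parallel, and this contradicts R\'emond's inequality.

\subsection*{Notations}
Subvarieties are closed and irreducible. The degree of a closed subset is the sum of the degrees of its components. A coset is a translate of an abelian subvariety. For a subvariety $Y\subseteq A$, we write $Y^\circ$ for the complement of the union of the cosets of positive dimension in $Y$. It is open, and it is non-empty if and only if $Y$ has finite stabilizer \cite{Kaw}. Tangent spaces are regarded as subspaces of $\Lie A$. We put $\|x\|=\hh(x)^{1/2}$. A sum over the places $v$ of a number field $E$ with the weights $[E_v:\IQ_v]/[E:\IQ]$ is written $\int\cdots dv$.

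\section{Reductions}

\subsection{Sequences}\label{subsec:seq}
We prove each theorem by contradiction, starting from a sequence of counterexamples over $\Qbar$ indexed by $i\in\mathbb N$, with $g$ and $d$ fixed. The sum map $C^g\to A$ is surjective, so $\deg_LA\leq g^gg!\,d^g$. Replacing $L$ by $(L\otimes[-1]^*L)^{\otimes4}$, we assume that $L$ is symmetric and gives a projectively normal embedding of bounded degree in a projective space of bounded dimension. From now on, $\hh$ is the N\'eron--Tate height of $L$.

Fix a non-principal ultrafilter on $\mathbb N$ and let $\Omega$ be the corresponding ultrapower of $\Qbar$. A sequence of closed subsets of bounded degree of a projective space is the same as a closed subset over $\Omega$, and this correspondence respects dimension, degree, and irreducibility \cite{vdDS}. Thus our sequences give varieties $A$, $C$, $X$ over $\Omega$. Conversely, any object of finite type over $\Omega$, such as a polarized quotient of $A$, gives a sequence of objects of bounded degree.

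We drop the index $i$, and assertions are meant for almost all $i$ in the sense of the ultrafilter. Quantities such as $n$ or $\hh(x)$ are sequences, and $\ll$, $O(\cdot)$, $o(\cdot)$ refer to the ultrafilter. A \emph{constant} does not depend on $i$. If $n$ is unbounded, then $[n]$ is not a morphism over $\Omega$, and we use it index by index only.

Let $\Ob\subseteq\Omega$ be the set of sequences of bounded degree over $\IQ$. For a real sequence $T\gg1$, put
\[ F_T=\{\alpha\in\Omega\mid h(\alpha)\ll T\}. \]
Both are algebraically closed subfields of $\Omega$. Similar bookkeeping is used in \cite{OAI,ZZ}. A \emph{large set} is a sequence of finite sets whose cardinalities tend to infinity.

\subsection{Uniform Mordell--Lang and Bogomolov}
We use the following two results of \cite[Theorems 1.1 and 1.2]{GGK}.

\begin{theorem}[Gao--Ge--K\"uhne]\label{thm:GGK}
Let $Y$ be a subvariety of a polarized abelian variety $A$ over $\Qbar$. There is $c>0$, depending only on $\dim A$ and $\deg Y$, with these properties.
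\begin{enumerate}
\item[(i)] A subgroup of $A(\Qbar)$ of rank $r$ contains at most $c^{1+r}$ points of $Y^\circ$.
\item[(ii)] If $Y$ generates $A$, then the points $x\in Y^\circ(\Qbar)$ with $\hh(x)\leq c^{-1}h^+(A)$ lie in a proper closed subset of $Y$ of degree at most $c$.
\end{enumerate}
\end{theorem}

\subsection{Theorem \ref{thm:ineq} implies Theorem \ref{thm:one}}
A configuration with a given integer $n$ and a given finite set of intersection points can be specialized to $\Qbar$, preserving (H), the condition $C\not\subseteq[n]X$, and the distinctness of the points. So if Theorem \ref{thm:one} fails, we are in the setting of Subsection \ref{subsec:seq}, with a large set of pairs $(x,y)\in X\times C$ such that $y=nx$ and the $y$ are distinct. If $n$ were bounded, then $C\cap[n]X$ would be an infinite closed subset of $C$ over $\Omega$. Hence $|n|\to\infty$.

Among the closed subsets of $X$ over $\Omega$ that contain the first coordinates of some large subset, choose a minimal one $X'$. It is irreducible, and we pass to the corresponding large subset. Suppose that $X'\subseteq a+B$ for an abelian subvariety $B\neq A$. Then all $y$ lie in $C\cap(na+B)$, which is a finite set over $\Omega$. This is impossible, so $X'$ generates $A$.

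Let $\pi$ be the quotient of $A$ by the identity component of the stabilizer of $X'$. Then $\pi(X')$ generates $\pi(A)$, has finite stabilizer, and has the same codimension as $X'$. The map $\pi|_C$ is finite. If $X$ is a translate of $C$, then $X'=X$ and $\pi$ is the identity. So Theorem \ref{thm:ineq} applies to $\pi(X')$ and $\pi(C)$. Since $n\pi(x)=\pi(y)$, each of our pairs satisfies $\pi(y)\in\Sigma$ or $\pi(x)\in Z$. The first alternative holds for boundedly many pairs. Thus a large subset has its first coordinates in $X'\cap\pi^{-1}(Z)\subsetneq X'$, which contradicts minimality. \qed

\section{Geometry}

In this section the ground field is algebraically closed of characteristic $0$, and $C$ is a curve generating an abelian variety $A$ of dimension $g\geq2$.

\subsection{Sums of subvarieties}
The next lemma is classical; compare \cite[Chapter 8]{Deb}.

\begin{lemma}\label{lem:sums}
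Let $Y,Y'\subseteq A$ be subvarieties.
\begin{enumerate}
\item[(i)] If $Y\neq A$, then $\dim(Y\pm C)=\dim Y+1$.
\item[(ii)] If $Y+Y'$ has finite stabilizer, then $\dim(Y+Y')=\dim Y+\dim Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (i) fails, then $C-C$ stabilizes $Y$, and so $Y=A$. For (ii) we may work over $\IC$. Put $Z=Y+Y'$ and suppose that the fibers of $Y\times Y'\to Z$ have positive dimension. For general $z\in Z$, choose a component of the fiber that meets the smooth locus of $Y\times Y'$, and let $E_z$ be its projection to $Y$. At a general point $u\in E_z$ we have $T_uE_z\subseteq T_uY\subseteq T_zZ$. These tangent spaces span the Lie algebra of the abelian subvariety $B_z\neq0$ generated by $E_z-E_z$. There are only countably many abelian subvarieties, so one $B\neq 0$ satisfies $\Lie B\subseteq T_zZ$ for a Zariski dense set of $z$. Then $B$ stabilizes $Z$, a contradiction.
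\end{proof}

\subsection{Descent}

\begin{proposition}\label{prop:descent}
Let $F\subseteq\Omega$ be algebraically closed fields. Let $A$ and a subvariety $X\subseteq A$ be defined over $F$, and let $C$ be defined over $\Omega$. Suppose that $X$ has finite stabilizer, that $\dim X\leq g-3$, and that $Z=X+C-C$ is defined over $F$. Then a translate of $C$ is defined over $F$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:sums} (i), $\dim Z=\dim X+2<g$. Let $B$ be the identity component of the stabilizer of $Z$ and let $\pi\colon A\to A/B$ be the quotient. As $\pi(Z)\neq A/B$, the same lemma gives $\dim\pi(Z)=\dim\pi(X)+2$. Hence $\dim X=\dim\pi(X)+\dim B$. So $B$ stabilizes $X$, and $B=0$.

Let $Y$ be the smallest subvariety defined over $F$ that contains $C-C$. The closed set $\{u\mid u+X\subseteq Z\}$ is defined over $F$, so $Y+X=Z$. Lemma \ref{lem:sums} (ii) gives $\dim Y=2$. Thus $C-C=Y$ is defined over $F$.

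Let $m>\max\{2,(\deg C)^2\}$ and let $y_0,\dots,y_m$ be independent generic points of $C$ in an extension $\Omega'$ of $\Omega$. Put $T_j=T_{y_j}C$. An $F$-derivation $\partial$ of $\Omega'$ induces the logarithmic derivative $\partial\colon A(\Omega')\to\Lie A\otimes\Omega'$. This is a homomorphism, and it maps a smooth point of a subvariety defined over $F$ into the tangent space at that point. Applied to $C-C$, this gives
\[ \partial y_j-\partial y_l\in T_j+T_l\qquad(j\neq l). \]
So the affine lines $\partial y_j+T_j$ meet pairwise. They are distinct and not coplanar, because $C$ generates $A$ and $g\geq3$. Hence they pass through one point. It follows that the vector $(\partial(y_j-y_0))_{1\leq j\leq m}$ lies in the image of $T_0\oplus\dots\oplus T_m$ under the difference map, for every $\partial$. Therefore the point $(y_j-y_0)_j$ has transcendence degree at most $m+1$ over $F$.

Over $\Omega$, this point is generic on the image $C_m$ of the difference map $C^{m+1}\to A^m$, and $\dim C_m=m+1$. So $C_m$ is defined over $F$. Choose a point of $C_m(F)$ with distinct coordinates. It shows that some translate $C'$ of $C$ contains $m$ points of $A(F)$. By B\'ezout's theorem, $C'$ is fixed by every automorphism of $\Omega$ over $F$.
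\end{proof}

The following lemma is needed only in Section \ref{sec:total}. Its use of many points on one curve is modelled on \cite{CHM}.

\begin{lemma}\label{lem:tuples}
Let $k_0\subseteq k$ be algebraically closed fields, with $A$ defined over $k_0$ and $C$ over $k$. Let $m$ exceed the dimension of the Chow variety of effective $1$-cycles of degree $\deg C$ on $A$. Let $y$ be a generic point of $C^m$ over $k$. If the locus of $y$ over $k_0$ contains $y+B$ for an abelian subvariety $B\subseteq A^m$, then $B$ lies in the diagonal.
\end{lemma}

\begin{proof}
The tuples in $A^m$ that lie on the support of a common effective $1$-cycle of degree $\deg C$ form a closed set $S$ defined over $k_0$. It contains $y$, hence $y+B$. Since $B$ is defined over $k_0$ and $y$ is generic, $C^m+B\subseteq S$.

Let $u\in B(k)$ and let $z$ be a generic point of $\prod_j(C+u_j)$ over $k$. All $z_j$ lie on one cycle $\Gamma$ of degree $\deg C$. If $\Gamma$ contained none of the curves $C+u_j$, then $z$ would be algebraic over $k(\Gamma)$, which the choice of $m$ excludes. So $\Gamma=C+u_l$ for some $l$. Then $C+u_j=C+u_l$ for all $j$. The stabilizer of $C$ is finite and $B$ is connected, so the lemma follows.
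\end{proof}

\subsection{A zero estimate}
Let $k$ and $N$ be positive integers. The \emph{index} of a non-zero power series $\sum f_{I,J}\,t^Iw^J$ in $t=(t_1,\dots,t_e)$ and one further variable $w$ is
\[ \min\Bigl\{\frac{|I|}{kN}+\frac Jk\ \Bigm|\ f_{I,J}\neq0\Bigr\}. \]
The idea of bounding indices by vanishing theorems is due to Esnault and Viehweg \cite{EV}.

\begin{proposition}\label{prop:zero}
Given $e\geq1$ and $\delta,\varepsilon>0$, there is $c$ with the following property. Let $N\geq c$ and let $P(t,w)\neq0$ be a polynomial of degree at most $\delta kN$ in $t$ and at most $\delta k$ in $w$. Then there are non-zero polynomials $R_1(t)$ and $R_2(w)$ of degree at most $c$ such that $R_1R_2$ vanishes at every point where $P$ has index at least $\varepsilon$.
\end{proposition}

\begin{proof}
On $\IP^e\times\IP^1$, consider the $\IQ$-divisor $\Delta=\frac3{\varepsilon k}\Div(P)$ and its multiplier ideal $\mathcal J(\Delta)$. By \cite[Proposition 9.4.26]{Laz}, $\mathcal J(\Delta)\otimes\mathcal O(c_1N,c_1)$ is globally generated for an integer $c_1=c_1(e,\delta,\varepsilon)$. Let $G(t,w)$ be a non-zero section.

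Suppose that $P$ has index at least $\varepsilon$ at $(t_0,w_0)$. Let $\nu$ be the monomial valuation at this point with weights $(1,\dots,1,N)$. Its log discrepancy is $e+N$, and $\nu(\Delta)\geq3N$. By the definition of the multiplier ideal, $\nu(G)>2N-e\geq N$. Hence $G(t,w_0)$ vanishes to order at least $N$ at $t_0$.

Write $G=\sum_{l=1}^\rho a_l(t)b_l(w)$ with linearly independent $a_l$, non-zero $b_l$, and $\rho\leq c_1+1$. Put $R_2=b_1$. The $a_l$ have a non-zero generalized Wronskian $\mathcal W(t)$ involving derivatives of order less than $\rho$, and $\deg\mathcal W\leq\rho c_1N$. If $b_1(w_0)\neq0$, then a column operation replaces $a_1$ by $G(t,w_0)$. So $\mathcal W$ vanishes to order at least $N-\rho\geq N/2$ at $t_0$.

The divisor $\Delta'=\frac{2e}N\Div(\mathcal W)$ on $\IP^e$ has degree at most $2e\rho c_1$ and multiplicity at least $e$ at each such $t_0$. Thus $\mathcal J(\Delta')$ vanishes at these points \cite[Proposition 9.3.2]{Laz}. A bounded twist of $\mathcal J(\Delta')$ is globally generated, and we take for $R_1$ a non-zero section of it.
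\end{proof}

\section{Arithmetic}

\subsection{Canonical metrics}
Our references are \cite{Zha,YZ} and \cite[Section 2]{Kue22}. Arithmetic intersection numbers are divided by the degree of the ground field. A rigidified symmetric line bundle $M$ on an abelian variety has a unique adelic metric with $[2]^*\Mt=4\Mt$. The map $M\mapsto\Mt$ extends linearly to $\NS_\IR$, commutes with pullback by homomorphisms, and takes ample classes to nef metrized classes. So, on a subvariety $Y$ of dimension $e$, the number $\Mt_0\cdots\Mt_e\cdot[Y]$ is multilinear in the $M_j$. By continuity it is non-negative whenever all $M_j$ are nef.

We use the projection formula in the following form \cite[Lemma 2.4]{Kue22}. For $f\colon Y\to Y'$ with $\dim Y'=e'\leq e$,
\begin{equation}\label{eq:proj}
f^*\Mt_0\cdots f^*\Mt_{e'}\cdot\Nt_1\cdots\Nt_{e-e'}\cdot[Y]=(\Mt_0\cdots\Mt_{e'}\cdot[Y'])\,(N_1\cdots N_{e-e'}\cdot[Y_\eta]),
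\end{equation}
where $Y_\eta$ is the generic fiber, which may be empty. The height of $Y\subseteq A$ is
\[ \hh(Y)=\frac{\Lt^{e+1}\cdot[Y]}{(e+1)\deg Y}. \]
We have $\hh(A)=0$. If $\mu(Y)$ denotes the essential minimum of $\hh$ on $Y$, then Zhang's inequalities \cite{Zha} give
\begin{equation}\label{eq:zhang}
\hh(Y)\leq\mu(Y)\leq(e+1)\hh(Y).
\end{equation}
Together with Theorem \ref{thm:GGK} (ii), they show that
\begin{equation}\label{eq:gap}
\hh(Y)\gg h^+(A)
\end{equation}
for every subvariety $Y$ over $\Omega$ that generates $A$ and has finite stabilizer.

\subsection{Heights and fields of definition}

\begin{lemma}\label{lem:model}
Let $(A,L)$ be as in Subsection \ref{subsec:seq}, and write $h^+=h^+(A)$.
\begin{enumerate}
\item[(i)] The pair $(A,L)$ has a model over $F_{h^+}$. If it is defined over $\Ob$, then it has a model over $F_{h^+}\cap\Ob$.
\item[(ii)] Let $z_0,\dots,z_N$ be a basis of $H^0(A,L)$ on this model. There are $c_v\geq0$ with $\int c_v\,dv\ll h^+$ such that $|\log\max_l\|z_l\|_v|\leq c_v$ on $A(\IC_v)$ for the canonical metric. In particular, $|h-\hh|\ll h^+$ on $A(\Qbar)$.
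\item[(iii)] Let $T\gg h^+$. A subvariety $Y\subseteq A$ over $\Omega$ is defined over $F_T$ if and only if $\hh(Y)\ll T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Over $\Omega$, the variety $A$ is isogenous to a principally polarized abelian variety $A'$ with level $3$ structure, and $h^+(A')\ll h^+$. The moduli point of $A'$ has height $\ll h^+$ by Faltings's comparison of heights \cite[\S3]{Fal83}. It has bounded degree if $A$ is defined over $\Ob$. So $A'$ has a model over the stated algebraically closed field. The same is then true of $A$ and of its symmetric line bundles.

(ii) By projective normality, $[2]$ is given by quartic forms $f_l$ over $F_{h^+}$ with no common zero on $A$. The Nullstellensatz over $F_{h^+}$ gives
\[ \bigl|\log\max_l|f_l(z)|_v-4\log\max_l|z_l|_v\bigr|\leq c_v \]
on $A(\IC_v)$, with $\int c_v\,dv\ll h^+$. Now apply Tate's telescoping argument.

(iii) Suppose that $\hh(Y)\ll T$. By \eqref{eq:zhang} and (ii), we can choose a point of height $\ll T$ outside any given proper closed subset of $Y$. So $Y(F_T)$ is Zariski dense, and $Y$ is defined over $F_T$. Conversely, take a finite linear projection $Y\to\IP^{\dim Y}$ over $F_T$. The preimages of the points whose coordinates are roots of unity are dense and have height $\ll T$. So $\mu(Y)\ll T$.
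\end{proof}

We fix such a model and such coordinates from now on.

\subsection{Local charts}
As in \cite{BDK}, we need to approximate the canonical metric well enough for the error to be absorbed. The parameter $j$ below serves this purpose. Put $\theta_v=2c_v+\log^+|2|_v$, so that $\int\theta_v\,dv\ll h^+$.

\begin{lemma}\label{lem:charts}
Let $T\gg h^+$. Let $Y\subseteq A$ be a subvariety of dimension $e\geq 1$ and $t\colon Y\to\IP^e$ a finite linear projection, both defined over $F_T$. For every constant $j\geq1$ there are a dense open set $Y_0\subseteq t^{-1}(\IA^e)$ over $\Omega$, on which $t$ is \'etale, and a constant $\gamma_j$ with the following property. For each $x\in Y_0(\Qbar)$ and each place $v$ of a field of definition of $x$ and the data, there are a radius $r_v\leq1$ and a $v$-adic neighborhood $U_v$ of $x$ such that
\begin{enumerate}
\item[(i)] $t$ maps $U_v$ isomorphically onto the open polydisc of radius $r_v$ about $t(x)$;
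\item[(ii)] $L^{\otimes4^j}$ has a frame $\sigma$ on $U_v$ with $\|\sigma(x)\|_v\leq\exp(\theta_v)\|\sigma(x')\|_v$ for all $x'\in U_v$;
\item[(iii)] $\int\log(1/r_v)\,dv\leq\gamma_j(\hh(x)+T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma_l=[2^j]^*z_l$, omitting those that vanish on $Y$. Choose an affine $Y_0$ over $F_T$ on which $t$ is \'etale and no $\sigma_l$ has a zero. Present it by equations $G_1(t,b)=\dots=G_r(t,b)=0$ in $b=(b_1,\dots,b_r)$ with $\partial G/\partial b$ invertible on $Y_0$. We may include all ratios $\sigma_l/\sigma_{l'}$ among the $b$'s.

Multiplying by the inverse of the Jacobian at $x$, we rewrite the equations as
\[ b-b(x)=\Phi(t-t(x),b-b(x)). \]
Here $\Phi$ has bounded degree, no constant term, and no term of degree one in its second argument alone. Its coefficients are fixed polynomials over $F_T$ in $t(x)$ and $b(x)$. Let $\Lambda_v\geq1$ be the maximum of $1$ and their absolute values, multiplied by a large constant if $v$ is archimedean. Then $\int\log\Lambda_v\,dv\ll\hh(x)+T$, uniformly in $x$. For $|t-t(x)|_v<r_v:=\Lambda_v^{-2}$, iteration of $\Phi$ converges to an analytic solution with $|b-b(x)|_v\leq1$. This gives (i) and (iii).

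Let $\sigma$ be a $\sigma_l$ of largest norm at $x$. On $U_v$ all ratios $\sigma_l/\sigma$ have absolute value at most $\max\{1,|2|_v\}$. Since $[2^j]^*\Lt=4^j\Lt$, we also have $|\log\max_l\|\sigma_l\|_v|\leq c_v$. This gives (ii).
\end{proof}

\section{Lower height bounds}

\subsection{The height of a sum}
For multiples of a curve in its Jacobian, the quadratic form in the next lemma was computed explicitly by de Jong \cite{dJ}.

\begin{lemma}\label{lem:quadratic}
Let $Y_1,\dots,Y_k\subseteq A$ be subvarieties over $\Omega$ of dimensions $e_1,\dots,e_k$, and suppose that their sum has dimension $E=\sum e_j$. There is a positive semidefinite quadratic form $q$ on $\IR^k$ such that
\[ \hh([a_1]Y_1+\dots+[a_k]Y_k)=q(a) \]
for all non-zero integers $a_1,\dots,a_k$. Moreover, $q(a)\ll\sum a_j^2\,\hh(Y_j)$, uniformly in $a\in\IR^k$.
\end{lemma}

\begin{proof}
Put $Y=\prod Y_j$ and $L_j=\pr_j^*L$. Let $Q_a$ be the pullback of $L$ by $z\mapsto\sum a_jz_j$. By the theorem of the cube, $Q_a=\sum a_j^2L_j+\sum_{j<l}a_ja_lP_{jl}$ with classes $P_{jl}$ independent of $a$. This formula defines a nef class for all real $a$. With $N_a=\sum a_j^2L_j$, the class $kN_a-Q_a$ is nef as well. So \eqref{eq:proj} gives, on $Y$,
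\[ 0\leq Q_a^E\leq k^EN_a^E,\qquad 0\leq\Qt_a^{E+1}\leq k^{E+1}\Nt_a^{E+1}=k^{E+1}(E+1)N_a^E\sum_ja_j^2\,\hh(Y_j). \]
Now $N_a^E$ is a constant multiple of $\prod a_j^{2e_j}$. Hence this monomial divides the homogeneous polynomials $Q_a^E$ and $\Qt_a^{E+1}$, which have degrees $2E$ and $2E+2$. We can therefore write
\begin{equation}\label{eq:factor}
Q_a^E=\kappa\prod_ja_j^{2e_j},\qquad\Qt_a^{E+1}=(E+1)\,\kappa\,q(a)\prod_ja_j^{2e_j}.
\end{equation}
The hypothesis says that the bounded integer $\kappa$ is positive. The assertions follow from the projection formula for generically finite maps.
\end{proof}

\subsection{The leading coefficient}
A \emph{real projector} is an idempotent of $\mathrm{End}(A)\otimes\IR$ fixed by the Rosati involution. Its rank is its rank on $\Lie A$.

\begin{lemma}\label{lem:projector}
Let $\pi$ be a real projector of rank $r$, let $X\subseteq A$ have dimension $e\geq r$, and let $N_1,\dots,N_{e-r}\in\NS(A)_\IR$ be nef. Then $(\pi^*\Lt)^{r+1}\cdot\Nt_1\cdots\Nt_{e-r}\cdot[X]=0$.
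\end{lemma}

\begin{proof}
For every homomorphism $f\colon A^2\to A$, equation \eqref{eq:proj} and $\hh(A)=0$ give
\[ (f^*\Lt)^{g+1}\cdot\pr_1^*\Nt_1\cdots\pr_1^*\Nt_{e-r}\cdot(\pr_2^*\Lt)^r\cdot[X\times A]=0. \]
This identity is polynomial in $f$, so it holds for real $f$. Take $f(z,z')=\pi z+(1-\pi)z'$. Then $f^*L=\pr_1^*\pi^*L+\pr_2^*(1-\pi)^*L$. After expansion all terms are non-negative, so all vanish. By \eqref{eq:proj}, one of them is a positive multiple of the number in the lemma, because $((1-\pi)^*L)^{g-r}\cdot L^r>0$.
\end{proof}

\begin{lemma}\label{lem:leading}
Let $C$ generate $A$ and let $e=\dim X\leq g-2$. The quadratic form $q$ of the pair $(X,C)$ satisfies $q(1,0)\gg\hh(X)$.
\end{lemma}

\begin{proof}
The form exists by Lemma \ref{lem:sums} (i). Write $Q_{(a,b)}=a^2L_1+abP+b^2L_2$ and $\delta=\deg C$. Comparing the coefficients of $a^{2e+2}b^2$ in \eqref{eq:factor}, we find
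\[ \kappa\,q(1,0)=\Bigl(\Lt_1^{e+1}\Lt_2+\frac{e+1}2\,\Lt_1^e\Pt^2\Bigr)\cdot[X\times C]. \]
Consider the Deligne pairing $\langle\Pt,\Pt\rangle$ along the normalization of $C$; see \cite[Chapter 4]{YZ}. It is a metrized line bundle on $A$. Since $([2]\times\mathrm{id})^*\Pt=2\Pt$, pullback by $[2]$ multiplies it by $4$. So it equals $-2\Mt$ for a class $M$ with $2M\in\NS(A)$. The projection formula for the pairing gives
\begin{equation}\label{eq:leading}
\kappa\,q(1,0)=\Lt^e\cdot(\delta\Lt-(e+1)\Mt)\cdot[X].
\end{equation}

We compute $M$ over $\IC$. Let $H$ be the Hermitian form of $L$. On the complex plane spanned by $(\xi,0)$ and $(0,\tau)$, the form $c_1(Q_{(1,1)})^2$ has density $2(H(\xi,\xi)H(\tau,\tau)-|H(\xi,\tau)|^2)$. So $c_1(P)^2$ has density $-2|H(\xi,\tau)|^2$. Integrating along $C$, we see that $M$ has the Hermitian form
\[ \xi\longmapsto\int_C\frac{|H(\xi,\tau_y)|^2}{H(\tau_y,\tau_y)}\,c_1(L), \]
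where $\tau_y$ spans $T_yC$. This form is positive definite, because $C$ generates $A$, and its trace with respect to $H$ is $\delta$. Let $\lambda_j$ be its distinct eigenvalues and $g_j$ their multiplicities. Then
\[ \sum_j g_j\lambda_j=\delta,\qquad\prod_j\lambda_j^{g_j}=\frac{M^g}{L^g}\geq\frac1{2^gL^g}. \]
So the least eigenvalue $\lambda$ satisfies $\lambda\gg1$.

The class $M$ corresponds to a Rosati-symmetric element of $\mathrm{End}(A)\otimes\IQ$. Its spectral projectors $\pi_j$ are real polynomials in it, so they are real projectors of rank $g_j$. The classes $E_j=\pi_j^*L$ are nef, with $L=\sum E_j$ and $M=\sum\lambda_jE_j$. Thus the right-hand side of \eqref{eq:leading} equals
\[ \sum_{\sum m_j=e+1}\frac{(e+1)!}{\prod m_j!}\Bigl(\sum_j(g_j-m_j)\lambda_j\Bigr)\prod_j\widetilde E_j^{\,m_j}\cdot[X]. \]
By Lemma \ref{lem:projector}, only terms with $m_j\leq g_j$ for all $j$ contribute. For these the inner sum is at least $\lambda$, since $e+1<g$. All the intersection numbers are non-negative. Hence $\kappa\,q(1,0)\geq\lambda\,\Lt^{e+1}\cdot[X]$.
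\end{proof}

\subsection{The height of $[n]X-C$}
Let $X$ and $C$ be as in Theorem \ref{thm:ineq}, and let $|n|\to\infty$. Replacing $(X,C)$ by $(X+u,C+nu)$ changes neither the hypotheses nor the variety $W=[n]X-C$. We call the pair \emph{centered} if
\[ T=n^2\hh(X)+\hh(C) \]
is at most twice the infimum of the same quantity over all these translates. The infimum is positive by \eqref{eq:gap}, so a centered translate exists.

\begin{proposition}\label{prop:lower}
If $(X,C)$ is centered, then $\hh(W)\gg T$.
\end{proposition}

\begin{proof}
Put $R=\hh(X)+\hh(W)$. Then $R\gg h^+$ by \eqref{eq:gap}.

\emph{Step 1: some translate of $C$ has height $\ll R$.} This is clear if $X$ is a translate of $C$. So suppose that $e=\dim X\leq g-3$, and let $q_3$ be the quadratic form of $(X,C,C)$. For every positive integer $r$, \eqref{eq:zhang} and the parallelogram law give
\[ q_3(rn,-r,1)=\hh([r]W+C)\leq2r^2\mu(W)+2\mu(C). \]
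For each fixed $i$, divide by $r^2$ and let $r\to\infty$. This gives $q_3(n,-1,0)\leq2(e+2)\hh(W)$. By symmetry the same bound holds for $q_3(n,0,-1)$. As $q_3$ is positive semidefinite, taking the difference gives $q_3(0,1,-1)\ll\hh(W)$. Therefore
\[ \hh(X+C-C)=q_3(1,1,-1)\leq2q_3(1,0,0)+2q_3(0,1,-1)\ll R. \]
By Lemma \ref{lem:model}, the varieties $A$, $X$, and $X+C-C$ are defined over $F_R$. By Proposition \ref{prop:descent}, so is a translate of $C$. Its height is $\ll R$, again by Lemma \ref{lem:model}.

\emph{Step 2.} Write this translate as $C+nu$, and let $q$ be the form of $(X+u,C+nu)$. Lemmas \ref{lem:leading} and \ref{lem:quadratic} give
\[ n^2\hh(X+u)\ll q(n,0)\leq2q(n,-1)+2q(0,1)\ll\hh(W)+\hh(C+nu)\ll R. \]
Since $(X,C)$ is centered, $T\ll R\leq T/n^2+\hh(W)$. The claim follows because $|n|\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:ineq}}

Suppose that the theorem is false, and let the $i$-th term of our sequence be a counterexample for the constant $c=i$. Then $|n|\to\infty$. We may assume that $(X,C)$ is centered; this accounts for the point $u$. By \eqref{eq:gap}, we have $\hh(X),\hh(C)\gg h^+$ and $T\gg n^2h^+$. It suffices to find a proper closed subset $Z\subseteq X$ and a finite subset $\Sigma\subseteq C$, both over $\Omega$, outside which
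\begin{equation}\label{eq:goal}
\hh(nx-y)\gg n^2\hh(x)+\hh(y)+T
\end{equation}
holds uniformly in $x$ and $y$.

\subsection{Construction of a small section}
Let $e=\dim X$. On $X\times C$ consider $\varphi_\pm(x,y)=nx\pm y$ and the line bundles
\[ Q=\varphi_-^*L,\qquad Q'=\varphi_+^*L,\qquad N=n^2L_1+L_2. \]
They satisfy $\Qt+\Qt'=2\Nt$. Let $\Nt(T)$ be $\Nt$ with its archimedean metrics multiplied by $\exp(-T)$. By \eqref{eq:factor} and Proposition \ref{prop:lower},
\[ \Qt^{e+2}\gg n^{2e}T,\qquad\Qt^{e+1}\cdot\Nt(T)\leq2^{e+1}\Nt(T)^{e+2}\ll n^{2e}T. \]
So there is a rational constant $\eta\in(0,1)$ with $\Qt^{e+2}>(e+2)\eta\,\Qt^{e+1}\cdot\Nt(T)$. By Yuan's bigness theorem (\cite{Yuan}, \cite[Theorem 5.2.2]{YZ}), $\Qt-\eta\Nt(T)$ is arithmetically big. Hence there are a positive integer $k$, depending on $i$, and a non-zero section $s$ of $k(Q-\eta N)$ such that
\begin{equation}\label{eq:small}
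\int\log\sup\|s\|_v\,dv\leq-k\eta T.
\end{equation}
Taking a power of $s$, we may assume that $k$ is as divisible as we need.

\subsection{The index}
By Lemma \ref{lem:model}, $X$ is defined over $F_{\hh(X)}$ and $C$ over $F_{\hh(C)}$. Choose finite linear projections $t\colon X\to\IP^e$ and $w\colon C\to\IP^1$ over these fields. Let $j$ be a constant, to be fixed below. Lemma \ref{lem:charts} gives open sets $X_0$ and $C_0$ and a constant $\gamma_j$ valid for both.

Let $p=(x,y)\in(X_0\times C_0)(\Qbar)$. Expand $s$ at $p$ in the coordinates $(t,w)$, using a local frame, and take the index with weights $1/(kn^2)$ and $1/k$. Let $(I,J)$ attain the minimum. All coefficients of smaller weight vanish. So the index does not depend on the frame, and the coefficient at $(I,J)$ defines a non-zero element $\xi$ of the fiber of $k(Q-\eta N)$ at $p$, independent of the frame. If $s$ is multiplied by a section that does not vanish at $p$, then $\xi$ is multiplied by its value at $p$.

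\subsection{Points of small index}
Suppose that the index at $p$ is less than a constant $\varepsilon$, to be fixed below. Then $|I|\leq\varepsilon kn^2$ and $J\leq\varepsilon k$.

At a place $v$, choose a coordinate $z_l$ with $\|z_l(nx+y)\|_v\geq\exp(-c_v)$. Its supremum norm is at most $\exp(c_v)$. The product $s\otimes(\varphi_+^*z_l)^{\otimes k}$ is a section of $(2-\eta)k(n^2L_1+L_2)$. Trivialize this bundle by powers of the frames of Lemma \ref{lem:charts} at $x$ and $y$, and let $r_v$ and $r_v'$ be the two radii. Cauchy's inequality gives
\[ \log\|\xi\|_v\leq\log\sup\|s\|_v+2kc_v+\frac{2k(n^2+1)}{4^j}\,\theta_v+|I|\log\frac1{r_v}+J\log\frac1{r_v'}. \]
On the other hand,
\[ \int\log\|\xi\|_v\,dv=-k\bigl(\hh(nx-y)-\eta(n^2\hh(x)+\hh(y))\bigr). \]
We sum over $v$, use \eqref{eq:small} and $h^+\ll T/n^2$, and obtain
\[ \hh(nx-y)\geq(\eta-\varepsilon\gamma_j)\bigl(n^2\hh(x)+\hh(y)+T\bigr)-\gamma\,(n^{-2}+4^{-j})\,T \]
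with a constant $\gamma$ that is independent of $j$, $\varepsilon$, and $p$. Choose $j$ with $\gamma4^{-j}\leq\eta/4$, and then put $\varepsilon=\eta/(4\gamma_j)$. Since $|n|\to\infty$, this proves \eqref{eq:goal} at $p$.

\subsection{Points of large index}
Choose $l$ such that $s'=s\otimes(\varphi_+^*z_l)^{\otimes k}$ is not zero. Let $P$ be the norm of $s'$ under the finite map $t\times w$, and let $\delta$ be the degree of this map, which is bounded. Then $P$ is a non-zero form of bidegree at most $(2\delta kn^2,2\delta k)$. The pullback of $P$ is divisible by $s'$ on the smooth variety $X_0\times C_0$. So the index of $P$ at $(t(x),w(y))$ is at least the index of $s$ at $(x,y)$.

Apply Proposition \ref{prop:zero} with $n^2$ in the role of $N$. It gives non-zero polynomials $R_1$ and $R_2$ of bounded degree such that $R_1(t(x))R_2(w(y))=0$ whenever $s$ has index at least $\varepsilon$ at $(x,y)$. Thus \eqref{eq:goal} holds outside
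\[ Z=(X\setminus X_0)\cup\{R_1\circ t=0\},\qquad\Sigma=(C\setminus C_0)\cup\{R_2\circ w=0\}. \]
This completes the proofs of Theorems \ref{thm:ineq} and \ref{thm:one}. \qed

\section{Proof of Theorem \ref{thm:all}}\label{sec:total}

We assume (V) throughout this section.

\subsection{Two inequalities}
The function $d(\cdot)$ increases with the field and is subadditive in composita. For $\alpha$ of bounded degree, $d(\IQ(\alpha))\ll h(\alpha)+1$.

\begin{lemma}\label{lem:vojta}
Let $F=F_T\cap\Ob$ and let $B$ be an abelian variety over $F$ with a projective embedding. If $z\in B(\Ob)$ satisfies $d(\IQ(z))\ll T$, then the locus of $z$ over $F$ is a coset.
\end{lemma}

\begin{proof}
Let $Y$ be the locus. After dividing by its stabilizer, we have to show that $Y$ is a point. Suppose that $\dim Y>0$. Then a resolution of $Y$ is of general type \cite[\S10]{Ueno}. It is defined over a finitely generated subfield $k_1\subseteq F$. Spread it out to a morphism $f\colon\mathcal Y\to S$ of smooth, projective, geometrically integral varieties over a number field $K_0$, where $S$ has function field $k_1$.

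The point $z$ defines a sequence $p$ of points of bounded degree on $\mathcal Y$. It avoids each fixed proper closed subset for almost all $i$. The coordinates of $f(p)$ lie in $F$, so $h(f(p))\ll T$ and $d(K_0(p))\ll T$.

The canonical class of $\mathcal Y$ is big on the generic fiber of $f$. Hence there are an integer $a>0$, a divisor $M$ on $S$, and an ample divisor $H$ on $\mathcal Y$ such that $aK_{\mathcal Y}+f^*M-H$ is linearly equivalent to an effective divisor. By (V) with $\varepsilon=1/(2a)$,
\[ h_H(p)\leq a\,h_{K_{\mathcal Y}}(p)+O(T)\leq\tfrac12h_H(p)+O(T). \]
So $z\in Y(F)$, which contradicts $\dim Y>0$.
\end{proof}

We also need R\'emond's inequality \cite[Th\'eor\`eme 1.1]{Rem}; see also the appendix of \cite{GGK}. Its conditions on angles and on ratios of heights depend only on dimensions and degrees. Its height threshold is linear in the height of the subvariety, the height of the addition law, and $\sup|h-\hh|$. In our language it has the following consequence.

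\begin{theorem}[R\'emond]\label{thm:remond}
Let $R\gg h^+(A)$ and let $Y\subseteq A$ be a subvariety of dimension $e\geq1$ defined over $F_R$. There are no points $v_1,\dots,v_{e+1}\in Y^\circ(\Omega)$ such that $R=o(\|v_1\|^2)$, such that $\|v_j\|=o(\|v_{j+1}\|)$ for all $j$, and such that the angle between $v_j$ and $v_{j+1}$ tends to $0$ for all $j$.
\end{theorem}

\subsection{Reduction to points of bounded degree}
Suppose that Theorem \ref{thm:all} is false. Then $A$, $C$, and $X$ are defined over $\Ob$, and there is a large set of triples $(n,x,y)$ with $x\in X$, $y=nx\in C$, $C\not\subseteq[n]X$, and distinct $y$. By Theorem \ref{thm:one}, the points $y$ have bounded degree, and we may assume that the integers $n$ are distinct. After passing to a large subset and possibly replacing $X$ by $-X$, we may assume that they are positive. From here on, we use only that $X$ has codimension at least $2$.

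Replace $X$ by a closed subset that is defined over $\Ob$, contains the points $x$ of a large subset, and is minimal with these properties. Then $X$ is irreducible. Divide $A$ by the identity component of the stabilizer of $X$. The quotient has dimension at least $2$ and the quotient map is finite on $C$, so we can keep the $y$ distinct. Minimality is preserved, and $X$ now has finite stabilizer. If $X$ were a point, then all $y$ would lie in one cyclic group, against Theorem \ref{thm:GGK} (i). So $\dim X\geq1$.

By minimality, we may assume that all $x$ lie in $X^\circ$. The conjugates of $x$ over a field of definition of $A$, $X$, and $y$ lie in $X^\circ\cap[n]^{-1}(y)$. By Theorem \ref{thm:GGK} (i), there are boundedly many. So the points $x$ have bounded degree. For any large subset, the Zariski closure over $\Omega$ of its points $x$ is therefore defined over $\Ob$, and so it equals $X$.

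Finally, let $B$ be the abelian subvariety generated by $X-X$. It has dimension at least $2$. Apply a surjective homomorphism from $A$ whose restriction to $B$ is an isogeny, and again keep a large subset with distinct $y$. We have reached the following situation.
\begin{itemize}
\item $A$ is defined over $\Ob$. Both $C$ and $X$ generate $A$ and have finite stabilizer.
\item There is a large set of triples $(n,x,y)$ with distinct $n>0$, distinct $y=nx\in C$, and $x\in X$ of bounded degree.
\item The points $x$ of every large subset are Zariski dense in $X$ over $\Omega$.
\end{itemize}
Choose a polarization as in Subsection \ref{subsec:seq} and a model of $A$ over $F_{h^+}\cap\Ob$. The isomorphism with this model is defined over $\Ob$, so our points still have bounded degree. The model descends to a countable algebraically closed field $k_0\subseteq F_{h^+}\cap\Ob$.

\subsection{Choice of solutions}
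Color a triple of real numbers $a<b<c$ according to whether $b-a\leq c-b$. Ramsey's theorem, applied to the numbers $1/n$, gives $\tau_*$ and a monotone list $\tau^{(1)},\dots,\tau^{(\nu)}$ of such numbers, with $\nu\to\infty$, all on one side of $\tau_*$, and
\[ |\tau^{(l+1)}-\tau_*|\geq2|\tau^{(l)}-\tau_*|. \]
Let $M$ be a large constant. Cut the list into $2M+1$ consecutive blocks of nearly equal length, and keep the $M$ blocks in even position. Each of them is a large set.

Let $k\supseteq k_0$ be a countable algebraically closed field of definition for $X$, $C$, and the exceptional set of $X$ in Theorem \ref{thm:GGK} (ii). Choose successively one triple $(n_j,x_j,y_j)$ from each block such that $x_j$ is generic on $X$, and $y_j$ is generic on $C$, over the field generated by $k$ and the points chosen before. This imposes countably many conditions, and any finite number of them can be met by the density above. So the choice is possible by countable saturation of ultrapowers.

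We then have $\hh(x_j)\gg h^+$. As the blocks are far from each other and from both ends of the list, $n_j\to\infty$, and $|n_j-n_l|\to\infty$ for $j\neq l$. Put $\tau_j=1/n_j$. For $j<l<l'$, the differences $\tau_l-\tau_j$ and $\tau_{l'}-\tau_j$ have the same sign, and
\begin{equation}\label{eq:scales}
|\tau_l-\tau_j|=o(|\tau_{l'}-\tau_j|).
\end{equation}

\subsection{The points $y_j$ are nearly equal}
Let $m\geq2$ be a constant as in Lemma \ref{lem:tuples}. For a set $S$ of $m$ indices put $T=\max_{j\in S}\hh(x_j)$ and $F=F_T\cap\Ob$. The points $x_j$ with $j\in S$ lie in $A(F)$. Index by index, $y_j=n_jx_j$ is rational over the field generated by the coordinates of $x_j$ and the coefficients defining $A$. Hence $y_S=(y_j)_{j\in S}$ satisfies $d(\IQ(y_S))\ll T$.

By Lemma \ref{lem:vojta}, the locus of $y_S$ over $F$ is a coset $y_S+B$. It lies in the locus over $k_0$, so $B$ lies in the diagonal by Lemma \ref{lem:tuples}. The differences of coordinates are therefore constant on this locus. It follows that $y_j-y_l\in A(F)$, that is, $\hh(y_j-y_l)\ll T$, for $j,l\in S$.

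Discard the $m-2$ indices for which $\|x_j\|$ is smallest. For two remaining indices $j$ and $l$ with $n_j<n_l$, let $S$ consist of $j$, $l$, and the discarded ones. We obtain
\[ \|y_j-y_l\|\ll\max\{\|x_j\|,\|x_l\|\}\leq\frac{\max\{\|y_j\|,\|y_l\|\}}{n_j}. \]
Renumber the remaining indices as $0,1,2,\dots$, keeping their order. As $n_j\to\infty$, we have $y_j=y_0+o(\|y_0\|)$ in $A(\Qbar)\otimes\IR$. Still for $n_j<n_l$,
\[ x_j-x_l=(\tau_j-\tau_l)y_j+\frac{y_j-y_l}{n_l}. \]
The last term has norm $\ll\|y_0\|/(n_jn_l)$, whereas $\tau_j-\tau_l=(n_l-n_j)/(n_jn_l)$ and $n_l-n_j\to\infty$. Therefore
\begin{equation}\label{eq:parallel}
v_j:=x_j-x_0=(\tau_j-\tau_0)\bigl(y_0+o(\|y_0\|)\bigr)\qquad(j\geq1).
\end{equation}

\subsection{Conclusion}
The $v_j$ are independent generic points of $Y=X-x_0$ over $k(x_0)$. In particular, they lie in $Y^\circ$. By \eqref{eq:scales} and \eqref{eq:parallel}, we have $\|v_j\|=o(\|v_{j+1}\|)$, and the angles between the $v_j$ tend to $0$.

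Let $\delta$ be a constant that bounds $\deg Y$ and the degree of the exceptional set of $Y$ in Theorem \ref{thm:GGK} (ii). Let $m'$ be the dimension of the space of forms of degree $\delta$ on the ambient projective space. By genericity, such a form vanishes at $v_1,\dots,v_{m'}$ only if it vanishes on $Y$. This has two consequences. First, these points do not all lie in the exceptional set, so $R=\hh(v_{m'})\gg h^+$. Second, $Y$ is cut out by the forms of degree $\delta$ that vanish at these points, so $Y$ is defined over $F_R$.

If $M\geq m+m'+\dim X$, then the points $v_{m'+1},\dots,v_{m'+\dim X+1}$ contradict Theorem \ref{thm:remond}. This proves Theorem \ref{thm:all}. \qed

\begin{proof}[Proof of Corollary \ref{cor:jac}]
The curve has degree $g$ for the principal polarization. For $|n|\geq2$ we have $\hh([n]C)=n^2\hh(C)>\hh(C)$, so $C\neq[n]C$. Theorem \ref{thm:all} with $X=C$ bounds the number of points $y=nx\in C$ that occur. For each such $y$, the corresponding points $x$ lie in a group of rank at most $1$. Theorem \ref{thm:GGK} (i) bounds their number.
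\end{proof}

\begin{thebibliography}{BCGT26}

\bibitem[BCGT26]{BCGT} F.~Barroero, L.~Capuano, T.~Ge, and F.~Tropeano, \emph{Degeneracy loci and unlikely intersections in abelian schemes}, arXiv:2610.06518.

\bibitem[BDK26]{BDK} F.~Barroero, G.~A. Dill, and L.~K\"uhne, \emph{Intersecting a curve in an abelian variety with multiples of another curve}, arXiv:2610.10212.

\bibitem[BH15]{BH} M.~Bays and P.~Habegger, \emph{A note on divisible points of curves}, Trans. Amer. Math. Soc. \textbf{367} (2015), 1313--1328.

\bibitem[Box24]{Box} G.~Boxall, \emph{Points on a curve with a power on a curve}, arXiv:2401.05024.

\bibitem[CHM97]{CHM} L.~Caporaso, J.~Harris, and B.~Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. \textbf{10} (1997), 1--35.

\bibitem[Deb05]{Deb} O.~Debarre, \emph{Complex tori and abelian varieties}, SMF/AMS Texts and Monographs 11, 2005.

\bibitem[DGH21]{DGH} V.~Dimitrov, Z.~Gao, and P.~Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. (2) \textbf{194} (2021), 237--298.

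\bibitem[DS84]{vdDS} L.~van den Dries and K.~Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. \textbf{76} (1984), 77--91.

\bibitem[EV84]{EV} H.~Esnault and E.~Viehweg, \emph{Dyson's lemma for polynomials in several variables (and the theorem of Roth)}, Invent. Math. \textbf{78} (1984), 445--490.

\bibitem[Fal83]{Fal83} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem[Fal91]{Fal91} G.~Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. (2) \textbf{133} (1991), 549--576.

\bibitem[GGK26]{GGK} Z.~Gao, T.~Ge, and L.~K\"uhne, \emph{The uniform Mordell--Lang conjecture}, Publ. Math. Inst. Hautes \'Etudes Sci. (2026), 189--235, doi:10.5802/pmihes.26.

\bibitem[Jon18]{dJ} R.~de Jong, \emph{N\'eron--Tate heights of cycles on Jacobians}, J. Algebraic Geom. \textbf{27} (2018), 339--381.

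\bibitem[Kaw80]{Kaw} Y.~Kawamata, \emph{On Bloch's conjecture}, Invent. Math. \textbf{57} (1980), 97--100.

\bibitem[K\"uh21]{Kue21} L.~K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

\bibitem[K\"uh22]{Kue22} L.~K\"uhne, \emph{Points of small height on semiabelian varieties}, J. Eur. Math. Soc. \textbf{24} (2022), 2077--2131.

\bibitem[Laz04]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Ope26]{OAI} OpenAI, \emph{The abelian Zilber--Pink conjecture}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Pin05]{Pink} R.~Pink, \emph{A common generalization of the conjectures of Andr\'e--Oort, Manin--Mumford, and Mordell--Lang}, preprint, 2005.

\bibitem[R\'em00]{Rem} G.~R\'emond, \emph{In\'egalit\'e de Vojta en dimension sup\'erieure}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{29} (2000), 101--151.

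\bibitem[Smi26]{Smi} D.~J. Smith, \emph{Points and their multiples on curves in powers of simple abelian varieties}, arXiv:2610.10209.

\bibitem[Uen75]{Ueno} K.~Ueno, \emph{Classification theory of algebraic varieties and compact complex spaces}, Lecture Notes in Math. 439, Springer, 1975.

\bibitem[Voj91]{Voj91} P.~Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. (2) \textbf{133} (1991), 509--548.

\bibitem[Voj98]{Voj98} P.~Vojta, \emph{A more general $abc$ conjecture}, Internat. Math. Res. Notices (1998), no.~21, 1103--1116.

\bibitem[Yua08]{Yuan} X.~Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. \textbf{173} (2008), 603--649.

\bibitem[YZ26]{YZ} X.~Yuan and S.-W. Zhang, \emph{Adelic line bundles on quasi-projective varieties}, Ann. of Math. Studies 221, Princeton University Press, 2026.

\bibitem[Zan12]{Zan} U.~Zannier, \emph{Some problems of unlikely intersections in arithmetic and geometry}, Ann. of Math. Studies 181, Princeton University Press, 2012.

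\bibitem[Zha95]{Zha} S.-W. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. \textbf{4} (1995), 281--300.

\bibitem[Zil02]{Zil} B.~Zilber, \emph{Exponential sums equations and the Schanuel conjecture}, J. London Math. Soc. (2) \textbf{65} (2002), 27--44.

\bibitem[ZZ26]{ZZ} L.~Zhang and W.~Zhang, \emph{Bourgain's conjecture for the two-torus via Vojta's height inequality}, arXiv:2612.21341.

\end{thebibliography}

\end{document}
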